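\documentclass[12pt]{amsart}
\usepackage{amsmath,amsfonts,amssymb,geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{example}[theorem]{Example}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\bk}{\mathbf{k}}
\newcommand{\bm}{\mathbf{m}}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\PPT}{PPT}

\begin{document}
\title{PPT Is the Only Semidefinite Theory of Entanglement}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Suppose that for every pair of local dimensions we are given a nonempty closed set of bipartite states, described by a semidefinite program of any finite size. We prove that if these sets are preserved by LOCC channels and by tensor products, then they consist either of all states or of the states that are positive under partial transposition (PPT). For any number of parties, the only such families are obtained by imposing the PPT condition on a set of cuts. The same holds for programs with exponential, power and quantum relative entropy constraints.

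Hence every nontrivial subadditive entanglement monotone computed by such a program vanishes exactly on the PPT states. In particular, none of them is an upper bound for the distillable key.

We also treat a single program, with no invariance assumption. If it accepts all separable states of $M_k\otimes M_k$, then it accepts a state of Schmidt number $k-O(\sqrt{k})$. If it accepts all states of Schmidt number at most two, then it accepts a state of Schmidt number $k$.
\end{abstract}

\section*{Introduction}

Let $M_k$ denote the complex matrices of order $k$. A separable state of $M_k\otimes M_m$ is positive under partial transposition (\cite{peres}), but there are entangled PPT states (\cite{pawel}). Many criteria were devised in order to search the gap between these two sets. Among them are the range criterion (\cite{pawel}), Cariello's inequality for the ranks of the symmetric and skew-symmetric parts of a state (\cite{cariello}), and the hierarchy of Doherty, Parrilo and Spedalieri (\cite{dps}).

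The PPT criterion owes its place in the theory to three properties. The set of states that pass it is described by a semidefinite program. It is preserved by local operations and classical communication (LOCC). It is also preserved by tensor products. The separable states have the last two properties, but not the first (\cite{fawzi}). The higher levels of the hierarchy of \cite{dps} have the first, but they are not invariant under local filtering. This suggests the following question:

\begin{quote}
Is there another criterion with these three properties, and can it detect some PPT entangled state?
\end{quote}

We prove that there is none. A closed, nonempty family of bipartite states with these properties is the family of PPT states or the family of all states. For $N$ parties there are exactly $2^{2^{N-1}-1}$ such families, one for each set of cuts on which the PPT condition is imposed (theorem \ref{classification}). No bound on the size of the programs is assumed, and the programs for different dimensions may be unrelated.

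In fact we allow more than semidefinite programs. Our class of \emph{representable} sets (definition \ref{defrep}) also includes everything that can be described by finitely many exponential cones, power cones, matrix geometric means and quantum relative entropies (theorem \ref{entropy}).

The classification explains a pattern in the theory of entanglement measures. The logarithmic negativity (\cite{vidal}), the Rains bound (\cite{rains}) and the $\kappa$-entanglement (\cite{wangwilde}) are subadditive LOCC monotones computed by programs of this kind, and each of them vanishes exactly on the PPT states. We show that this is forced (corollary \ref{monotones}). So no monotone of this kind detects PPT entanglement or bounds the distillable key from above.

Behind these results is a statement about one program. If a representable cone contains everything that can be obtained from a matrix $\rho$ by local filtering, then, up to local filtering, it contains the images of $\rho$ under strictly PPT maps into somewhat smaller systems (theorem \ref{transfer}). For instance, every strictly PPT state of $M_k\otimes M_m$ can be filtered out of a state accepted by any given relaxation of separability in $M_{k+1}\otimes M_{m+1}$. Johnston and Lovitz recently found PPT states of almost maximal Schmidt number (\cite{johnston}). It follows that \emph{every} representable relaxation of separability contains states of almost maximal Schmidt number (theorem \ref{schmidt1}). We also prove that no representable cone lies between the cones of Schmidt number at most $2$ and at most $\min(k,m)-1$ (theorem \ref{schmidt2}).

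The method descends from Scheiderer's disproof of the Helton--Nie conjecture (\cite{scheiderer}), in the elementary form given by Fawzi (\cite{fawzi}): a semidefinite lift is smooth near a generic point, and only sums of squares survive a rescaling around that point. Bodirsky, Kummer and Thom expressed this obstruction through completely positive maps of real closed fields (\cite{bkt}). For semidefinite programs, our theorem \ref{main} is a version of their principle at finite scale. These papers show that particular sets have no semidefinite description. We use the obstruction to find what every relaxation must contain, and we extend it to lifts that are not semialgebraic. Earlier results on the special role of transposition concern narrower classes of criteria, given by finitely many positive maps (\cite{skowronek}) or by linear maps that commute with channels (\cite{smith}).

Our results are about exact membership. The states that we find in a fixed relaxation may be very close to product states, so we claim nothing about approximation in trace norm. We also do not address the specific question on ranks raised in \cite{cariello}.

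The sections are arranged as follows. In Section 1, we show that a representable set contains certain signed combinations of its points. In Section 2, we apply this to quantum states and prove the classification. In Section 3, we prove the two theorems on the Schmidt number. In Section 4, we verify that relative entropy programs describe representable sets.

\section{Main Results}

All vector spaces in this section are real and finite dimensional, and analytic means real analytic. We write $\Sym_s$ for the real symmetric matrices of order $s$.

\begin{definition}\label{defrep}
An arc is a family of linear maps $\Pi_\lambda:\Sym_s\to E$ depending analytically on a parameter $\lambda$ in an open interval $I$. Let $K(\Pi)\subset E$ be the convex cone of all finite sums of elements $\Pi_\lambda(vv^t)$, with $\lambda\in I$ and $v\in\R^s$. A set $C$ is \textbf{representable} if
\begin{equation}\label{lift}
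C=\pi\big((K(\Pi^1)\times\cdots\times K(\Pi^p))\cap A\big),
\end{equation}
where $\Pi^1,\ldots,\Pi^p$ are arcs, $A$ is an affine subspace and $\pi$ is a linear map.
\end{definition}

\begin{remark}\label{closure}
With constant arcs, $(\ref{lift})$ gives exactly the spectrahedral shadows, that is, the projections of feasible sets of semidefinite programs. Representable sets are convex. They are stable under products, finite intersections, linear images and linear preimages.

If $C=\pi(K\cap A)$ is representable, bounded and nonempty, then the cone $\R_+C$ is representable. Indeed, write $A=a+A_0$ with $A_0$ linear. Then $\R_+C$ is the image of $\{(y,s)\in K\times\R_+:\ y-sa\in A_0\}$, because boundedness forces $\pi(y)=0$ for $y\in K\cap A_0$.
\end{remark}

\begin{definition}\label{defL}
Let $L(f)=\sum_\alpha c_\alpha f(\xi_\alpha)$ be a finite sum, where $\xi_\alpha\in\R^d$, $c_\alpha\in\R$ and $\sum_\alpha c_\alpha=1$. We say that $L$ is \textbf{$D$-positive} if $L(f)>0$ for every nonzero polynomial $f$ of degree at most $D$ that is a sum of squares of real polynomials. For a vector valued function $Y$ defined near $x_0\in\R^d$ and for small $t>0$, put
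$$L_{x_0,t}(Y)=\sum_\alpha c_\alpha Y(x_0+t\xi_\alpha).$$
\end{definition}

The coefficients $c_\alpha$ may be negative, so a convex set that contains the values of $Y$ need not contain $L_{x_0,t}(Y)$. We will show that a representable set does contain it, for suitable $x_0$ and $D$ and for small $t$ (theorem \ref{main}). Two lemmas are needed. For a function $u$ defined near $0\in\R^d$, write $\|u\|_t=\sup_{|\xi|\le1}|u(t\xi)|$.

\begin{lemma}\label{taylor}
Let $\mathcal U$ be a finite dimensional normed space of analytic functions on a connected open neighborhood of $0\in\R^d$. There are an integer $D$ and a constant $c$ with the following properties.
\begin{itemize}
\item[a)] For all small $t>0$ and all $u\in\mathcal U$, we have $\|u\|\le c\,t^{-D}\|u\|_t$.
\item[b)] If $t_j\to0$, $u_j\in\mathcal U$ and $\|u_j\|_{t_j}$ is bounded, then a subsequence of the functions $u_j(t_j\xi)$ converges, uniformly on bounded sets, to a polynomial of degree at most $D$.
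\end{itemize}
\end{lemma}
\begin{proof}
The subspaces of functions vanishing at $0$ to order greater than $D$ decrease with $D$ and have zero intersection. Choose $D$ for which this subspace is zero. Let $T_tu$ be the Taylor polynomial of order $D$ of $\xi\mapsto u(t\xi)$, and let $|T_tu|$ be its supremum on the unit ball. Then $u\mapsto|T_1u|$ is a norm on $\mathcal U$. Comparing coefficients, we get $|T_tu|\ge c_0t^D\|u\|$ for $0<t\le1$, with $c_0>0$. Thus, for every $R$ and all small $t$, Taylor's formula gives
$$\sup_{|\xi|\le R}|u(t\xi)-T_tu(\xi)|\le c_R\,t^{D+1}\|u\|\le c_Rc_0^{-1}\,t\,|T_tu|.$$
In particular $|T_tu|\le2\|u\|_t$ for small $t$, which proves $a)$. In $b)$, the polynomials $T_{t_j}u_j$ are therefore bounded, so a subsequence converges. The same estimate shows that $u_j(t_j\xi)$ has the same limit.
\end{proof}

In the next proof we use the following classical theorem (\cite[Theorem 7.1]{clr}). If $Q(\mu)$ is a real symmetric matrix polynomial of degree at most $2r$ in one variable, and $Q(\mu)\ge0$ for every $\mu\in\R$, then $Q=B^tB$ for a rectangular real matrix polynomial $B$ of degree at most $r$.

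\begin{lemma}\label{onearc}
Let $\Pi$ be an arc on $I$ and let $U\subset\R^d$ be open and nonempty. Let $\lambda:U\to I$ and $v:U\to\R^s$ be analytic, and put $Y(x)=\Pi_{\lambda(x)}(v(x)v(x)^t)$. Then there is a nonempty open set $U'\subset U$ such that for each $x_0\in U'$ there is an integer $D$ with the following property: if $L$ is $D$-positive, then $L_{x_0,t}(Y)\in K(\Pi)$ for all small $t>0$.
\end{lemma}
\begin{proof}
\textit{Step 1: choice of $U'$.} We may assume that $U$ is connected. If $\lambda$ is constant, replace $\Pi$ by the constant arc $\Pi_\lambda$, and then replace $\lambda$ by the first coordinate of $x$. This does not change $Y$ and does not enlarge the cone. So, after shrinking $U$, we may assume that $\lambda$ is the first function of an analytic coordinate system $(\lambda,y):U\to J\times B$, where $J$ is an open interval and $B$ is a ball.

Let $e$ be the maximum over $\mu\in J$ of the dimension of the span of $\{v(\mu,y):y\in B\}$. If $e=0$, there is nothing to prove. Otherwise, choose $y_1,\ldots,y_e\in B$ and shrink $J$ so that
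$$V(\mu)=\big(v(\mu,y_1),\ldots,v(\mu,y_e)\big)$$
has independent columns for every $\mu\in J$. Let $U'$ be the open set corresponding to this $J\times B$. By the maximality of $e$, we have $v=V(\lambda)w$ on $U'$, where $w=(V^tV)^{-1}V^tv$ is analytic. Note that $w(\mu,y_i)$ is the $i$th canonical vector of $\R^e$.

The arc $\Pi'_\mu(X)=\Pi_\mu(V(\mu)XV(\mu)^t)$, $\mu\in J$, generates a cone $K\subset K(\Pi)$, and $Y=\Pi'_\lambda(ww^t)$. Replace $E$ by the span of $K$. For $\ell\in E^*$, define $M_\ell(\mu)\in\Sym_e$ by $\ell(\Pi'_\mu(X))=\tr(M_\ell(\mu)X)$. Then
$$\ell\circ Y=w^tM_\ell(\lambda)w,$$
and the dual cone $K^*$ consists of those $\ell$ for which $M_\ell\ge0$ on $J$.

If $\ell\in K^*$ and $\ell\circ Y=0$ on $U'$, then the diagonal of $M_\ell$ vanishes on $J$. Hence $M_\ell=0$ and $\ell=0$. Fix norms on $E^*$ and on $\mathcal H=\{\ell\circ Y:\ell\in E^*\}$. By compactness, there is a constant $c_1$ such that
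\begin{equation}\label{bound}
\|\ell\|\le c_1\|\ell\circ Y\|\quad\text{for every }\ell\in K^*.
\end{equation}

\textit{Step 2: passage to a limit.} Fix $x_0\in U'$. After translations, $x_0=0$ and $\lambda(0)=0$. Let $D$ be given by lemma \ref{taylor} for $\mathcal H$, and let $L$ be $D$-positive.

Assume that $L_{0,t_j}(Y)\notin K$ for a sequence $t_j\to0$. By separation, there are nonzero $\ell_j\in K^*$ with $\ell_j(L_{0,t_j}(Y))\le0$. The functions $h_j=\ell_j\circ Y$ are nonzero by $(\ref{bound})$, so we can normalize them by $\|h_j\|_{t_j}=1$. By lemma \ref{taylor} and $(\ref{bound})$, we have $\|\ell_j\|=O(t_j^{-D})$. Moreover, along a subsequence, $h_j(t_j\xi)$ converges uniformly on bounded sets to a polynomial $f$ of degree at most $D$. This polynomial is nonzero and $L(f)\le0$. We will get a contradiction by proving that $f$ is a sum of squares.

\textit{Step 3: $f$ is a sum of squares.} Fix an integer $r$ with $2r>D$. Let $T_\ell$ be the Taylor polynomial of $M_\ell$ at $0$ of order $2r-1$. Choose $\delta>0$ with $[-\delta,\delta]\subset J$. Since $M_\ell$ is linear in $\ell$, there is a constant $c_2$ such that, in the operator norm,
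\begin{align*}
\|M_\ell(\mu)-T_\ell(\mu)\|&\le c_2\|\ell\|\mu^{2r}\quad\text{for }|\mu|\le\delta,\\
\|T_\ell(\mu)\|&\le c_2\|\ell\|\mu^{2r}\quad\text{for }|\mu|\ge\delta.
\end{align*}
Thus $Q_j(\mu)=T_{\ell_j}(\mu)+c_2\|\ell_j\|\mu^{2r}Id$ is positive semidefinite for every real $\mu$.

By the theorem quoted above, $g_j=w^tQ_j(\lambda)w$ is a sum of squares of elements of the fixed space
$$\mathcal U=\text{span}\{\lambda^aw_b:\ 0\le a\le r,\ 1\le b\le e\}.$$
Diagonalizing its Gram matrix, we can write $g_j=\sum_{i=1}^{n}u_{j,i}^2$, where $u_{j,i}\in\mathcal U$ and $n=\dim\mathcal U$.

On bounded sets $\lambda(t_j\xi)=O(t_j)$, so
$$g_j(t_j\xi)-h_j(t_j\xi)=O(\|\ell_j\|\,t_j^{2r})=O(t_j^{2r-D})\longrightarrow0.$$
Hence $g_j(t_j\xi)\to f$, and each sequence $\|u_{j,i}\|_{t_j}$ is bounded. By lemma \ref{taylor} applied to $\mathcal U$, along a further subsequence every $u_{j,i}(t_j\xi)$ converges to a polynomial $p_i$. Therefore $f=\sum_ip_i^2$.
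\end{proof}

\begin{theorem}\label{main}
Let $C$ be a representable set and let $P:\R^d\to C$ be analytic. There are a point $x_0\in\R^d$ and an integer $D$ such that, for every $D$-positive $L$,
$$L_{x_0,t}(P)\in C\quad\text{for all sufficiently small }t>0.$$
\end{theorem}
\begin{proof}
Write $C=\pi(K\cap A)$ as in $(\ref{lift})$, with $K=K(\Pi^1)\times\cdots\times K(\Pi^p)$. By Carath\'eodory's theorem, a bounded number of generators suffices to write every element of $K(\Pi^i)$. So $K$ is the image of an open subset $O$ of a Euclidean space under an analytic map $Y$, whose $i$th component is a finite sum $\sum_j\Pi^i_{\lambda_{ij}}(v_{ij}v_{ij}^t)$. Here the $\lambda_{ij}$ and $v_{ij}$ are the coordinates of $z\in O$. The set
$$\mathcal Z=\{(x,z)\in\R^d\times O:\ Y(z)\in A,\ \pi(Y(z))=P(x)\}$$
is defined by analytic equations, and it projects onto $\R^d$.

An analytic set is a countable union of analytic submanifolds (\cite[Section 2]{bm}). By Sard's theorem, the projection to $\R^d$ is a submersion at some point of one of them; otherwise $\R^d$ would have measure zero. Thus there is an analytic map $x\mapsto z(x)$, defined on a nonempty open set $U$, with $(x,z(x))\in\mathcal Z$.

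Apply lemma \ref{onearc} to each of the finitely many summands of $Y(z(x))$ in turn, shrinking $U$ each time. Take $x_0$ in the last open set, and let $D$ be the largest of the resulting integers. If $L$ is $D$-positive and $t$ is small, then $L_{x_0,t}(Y\circ z)\in K$. This point also lies in $A$, because $\sum_\alpha c_\alpha=1$. Its image under $\pi$ is $L_{x_0,t}(P)$.
\end{proof}

Clearly $D$ can be increased in theorem \ref{main}. We end this section with a standard way of producing $D$-positive functionals.

\begin{lemma}\label{extension}
Consider real polynomials of degree at most $D$ on $\R^d$.
\begin{itemize}
\item[a)] Let $\mathcal V$ be a subspace that contains a nonzero sum of squares. Let $L_0$ be a linear functional on $\mathcal V$ that is positive on every nonzero sum of squares in $\mathcal V$. Then some $D$-positive $L$ restricts to a positive multiple of $L_0$.
\item[b)] If $L(f)\ge0$ for every $D$-positive $L$, then $f$ is a sum of squares.
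\end{itemize}
\end{lemma}
\begin{proof}
Every linear functional on these polynomials is a finite combination of evaluations. The cone $\Sigma$ of sums of squares is closed and contains no line, so it has a compact convex base.

In $a)$, this base is disjoint from $\ker L_0$. Hence there is a functional that vanishes on $\ker L_0$ and is positive on $\Sigma\setminus\{0\}$. Its restriction to $\mathcal V$ is a multiple of $L_0$, and the multiple is positive because $\mathcal V\cap\Sigma\neq\{0\}$. Normalize it to take the value $1$ at the constant $1$.

In $b)$, if $f\notin\Sigma$, take a functional that is nonnegative on $\Sigma$ and negative at $f$. Add a small multiple of integration over the unit ball and normalize.
\end{proof}

\section{Applications to Quantum Information Theory}

Fix the number $N\ge2$ of parties. For $\bk=(k_1,\ldots,k_N)$, let $M_\bk=M_{k_1}\otimes\cdots\otimes M_{k_N}$, and let $H_\bk$ be the real space of its Hermitian elements. A state is a positive semidefinite element of trace one. In a tensor product of states, party $i$ holds the $i$th factor of each of them.

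For $S\subset\{1,\ldots,N\}$, let $\rho^{t_S}$ be the transposition of $\rho$ on the factors in $S$. Complementary sets give partial transposes with the same spectrum. So we call \textbf{cut} a nonempty subset of $\{2,\ldots,N\}$.

\begin{definition}\label{defPPT}
\begin{enumerate}
\item A local image of $\rho\in H_\bk$ is a matrix $A\rho A^*\in H_\bm$, where $A=A_1\otimes\cdots\otimes A_N$ and $A_i$ is any complex $m_i\times k_i$ matrix. A family of cones $C_\bk\subset H_\bk$, one for each $\bk$, is \textbf{invariant} if it contains all local images of its members.
\item For a set $\mathcal S$ of cuts, $\PPT(\mathcal S)$ is the family of states $\rho$, of all dimensions, such that $\rho^{t_S}\ge0$ for every $S\in\mathcal S$.
\item A Hermitian matrix is \textbf{PPT} if it and all its partial transposes are positive semidefinite. It is \textbf{strictly PPT} if they are all positive definite.
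\item A linear map $\Lambda:M_\bk\to M_\bm$ is a $($strictly$)$ \textbf{PPT map} if its Choi matrix $J(\Lambda)=\sum_{a,b}e_ae_b^t\otimes\Lambda(e_ae_b^t)$ is $($strictly$)$ PPT in $M_{k_1m_1}\otimes\cdots\otimes M_{k_Nm_N}$. No trace condition is imposed.
\end{enumerate}
\end{definition}

The next lemma rests on the correspondence between sums of squares and decomposable matrices. For two parties, this correspondence is \cite[Proposition 1]{fawzi}. We regard complex spaces as real spaces of twice the dimension.

\begin{lemma}\label{moments}
Let $\Omega\in H_{\mathbf n}$ be strictly PPT and let $D\ge2N$. There are a $D$-positive $L$ on $\C^{n_1}\times\cdots\times\C^{n_N}$ and $c>0$ such that $L(\xi\xi^*)=c\,\Omega$, where $\xi=\xi_1\otimes\cdots\otimes\xi_N$.
\end{lemma}
\begin{proof}
For $W\in H_{\mathbf n}$, let $f_W=\xi^*W\xi$. The matrices $\xi\xi^*$ span $H_{\mathbf n}$, so $f_W$ determines $W$. Define $L_0(f_W)=\tr(W\Omega)$. Since $f_{Id}$ is a sum of squares, by lemma \ref{extension} it suffices to show that $\tr(W\Omega)>0$ whenever $0\neq f_W=\sum_jq_j^2$.

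The polynomial $f_W$ is homogeneous of degree $2$ in each $\xi_i$, so each $q_j$ is real linear in each $\xi_i$. Hence $q_j=\sum_Su_{j,S}^*\,\xi^S$, where $S$ runs over the subsets of $\{1,\ldots,N\}$ and $\xi^S$ is obtained from $\xi$ by conjugating the factors in $S$.

Multiply the vectors $\xi_i$ by independent phases. Then $f_W$ does not change, while the $2^N$ terms of $q_j$ are multiplied by distinct characters. Averaging $\sum_j|q_j|^2$ over the phases, we obtain $f_W=\sum_{j,S}|u_{j,S}^*\,\xi^S|^2$.

Since $\xi^S(\xi^S)^*=(\xi\xi^*)^{t_S}$, this means that $W=\sum_{j,S}(u_{j,S}u_{j,S}^*)^{t_S}$. Thus $\tr(W\Omega)=\sum_{j,S}u_{j,S}^*\,\Omega^{t_S}u_{j,S}>0$.
\end{proof}

\begin{theorem}\label{transfer}
Let $\rho\in H_\bk$, and let $C\subset H_{\bk+\bm}$ be a representable cone that contains all local images of $\rho$ in $H_{\bk+\bm}$. If $\Lambda:M_\bk\to M_\bm$ is a strictly PPT map, then $\Lambda(\rho)$ is a local image of an element of $C$.
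\end{theorem}
\begin{proof}
For a tuple $Z=(Z_1,\ldots,Z_N)$ of $m_i\times k_i$ matrices, put
$$A_i(Z)=\begin{pmatrix}Id\\Z_i\end{pmatrix},\qquad A(Z)=A_1(Z)\otimes\cdots\otimes A_N(Z),\qquad P(Z)=A(Z)\rho A(Z)^*.$$
Then $P$ is a polynomial map into $C$. Let $Z^0$ and $D\ge2N$ be the point and the integer given by theorem \ref{main}.

Let $\xi_i$ be $m_i\times k_i$ matrices and $\xi=\xi_1\otimes\cdots\otimes\xi_N$. The Choi matrix of $X\mapsto\xi X\xi^*$ is $\hat\xi\hat\xi^*$, where $\hat\xi$ is the tensor product of the vectors $\hat\xi_i=\sum_ae_a\otimes\xi_ie_a$. By lemma \ref{moments}, there are a $D$-positive $L$ and $c>0$ with $L(\hat\xi\hat\xi^*)=cJ(\Lambda)$. Equivalently, $L(\xi X\xi^*)=c\Lambda(X)$ for every $X$.

Fix a small $t>0$ for which $\gamma=L_{Z^0,t}(P)\in C$. Let
$$B_i=t^{-1}\begin{pmatrix}-Z_i^0&Id\end{pmatrix},\qquad B=B_1\otimes\cdots\otimes B_N.$$
The product of $B_i$ with $A_i$, evaluated at the point with entries $Z_i^0+t\xi_i$, is $\xi_i$. Hence
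$$B\gamma B^*=L(\xi\rho\xi^*)=c\Lambda(\rho).$$
The constant $c$ can be absorbed in $B_1$.
\end{proof}

\begin{corollary}\label{relaxation}
Let $\mathbf 1=(1,\ldots,1)$, and let $C\subset H_{\bm+\mathbf 1}$ be a representable cone that contains all product states. Then every strictly PPT state of $H_\bm$ is a local image of a state in $C$.
\end{corollary}
\begin{proof}
Intersect $C$ with the positive semidefinite cone. Apply theorem \ref{transfer} with $\bk=\mathbf 1$ and $\rho=1$.
\end{proof}

\begin{corollary}\label{invariant}
An invariant family of closed representable cones is preserved by every PPT map. In particular:
\begin{itemize}
\item[a)] If it contains one state, then it contains all PPT states.
\item[b)] If its members are nonnegative on product states, then they are nonnegative on PPT states.
\end{itemize}
\end{corollary}
\begin{proof}
If $\Lambda$ is a PPT map and $\epsilon>0$, then $X\mapsto\Lambda(X)+\epsilon\tr(X)Id$ is strictly PPT. Apply theorem \ref{transfer} and let $\epsilon\to0$.

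Now let $\sigma$ be a PPT state. For $a)$, use the PPT map $X\mapsto\tr(X)\sigma$. For $b)$, use the PPT map $X\mapsto\tr(X\sigma)\in M_{\mathbf 1}$, and notice that $C_{\mathbf 1}\subset\R_+$.
\end{proof}

\begin{remark}\label{optimal}
No larger class of transformations would do. For fixed $\rho$, the cones $\{\Lambda(\rho):\Lambda\text{ is a PPT map}\}$ are spectrahedral shadows, hence so are their closures $($\cite{gn}$)$, and these closures form an invariant family. Thus $\sigma$ is a limit of images of $\rho$ under PPT maps if and only if $\sigma$ belongs to every invariant family of closed representable cones that contains $\rho$.
\end{remark}

Next, we bring in tensor products. Eggeling, Vollbrecht, Werner and Wolf proved that PPT channels distill every bipartite state that is not PPT (\cite{evww}). We need a multipartite statement of this kind. It is simple, since our maps need not preserve the trace.

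\begin{lemma}\label{activation}
Let $\mathcal S$ be a set of cuts. Let $\rho$ be a state such that $\rho^{t_T}$ has a negative eigenvalue for every cut $T\notin\mathcal S$. For each $\sigma\in\PPT(\mathcal S)$, there are PPT maps $\Lambda_n$ such that $\Lambda_n(\rho^{\otimes n})\to\sigma$.
\end{lemma}
\begin{proof}
Partial transposition preserves the Frobenius norm, so every partial transpose of a state has operator norm at most $1$. For each cut $T\notin\mathcal S$, choose a unit vector $z_T$ with $z_T^*\rho^{t_T}z_T<0$, and put
$$G_T=Id+\tfrac12(z_Tz_T^*)^{t_T}.$$
Then $G_T$ is PPT, $G_T^{t_T}\ge Id$ and $0<\tr(G_T\rho)<1$. Define
$$\Lambda_n(X)=\tr(X)\,\sigma+\sum_{T\notin\mathcal S}\tr(G_T^{\otimes n}X)\,Id.$$
We have $\Lambda_n(\rho^{\otimes n})=\sigma+\sum_T\tr(G_T\rho)^nId\to\sigma$.

For $S\subset\{2,\ldots,N\}$,
$$J(\Lambda_n)^{t_S}=Id\otimes\sigma^{t_S}+\sum_{T\notin\mathcal S}\big((G_T^{t_S})^t\big)^{\otimes n}\otimes Id.$$
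All terms of the sum are positive semidefinite. If $S$ is empty or $S\in\mathcal S$, then so is $Id\otimes\sigma^{t_S}$. Otherwise, the term with $T=S$ is at least $Id$, while $Id\otimes\sigma^{t_S}\ge-Id$. Hence $\Lambda_n$ is a PPT map.
\end{proof}

\begin{theorem}\label{classification}
For every $\bk$, let $\mathcal F_\bk$ be a closed representable set of states of $M_\bk$. Assume that the family $\mathcal F$ is not empty and is preserved by LOCC channels and by tensor products. Then $\mathcal F=\PPT(\mathcal S)$ for a unique set $\mathcal S$ of cuts. Conversely, every $\PPT(\mathcal S)$ has these properties.

In particular, for two parties, $\mathcal F$ consists of the PPT states or of all states.
\end{theorem}
\begin{proof}
An LOCC channel can prepare any product state, so no $\mathcal F_\bk$ is empty. By remark \ref{closure}, the cones $C_\bk=\R_+\mathcal F_\bk$ are representable. They are also closed.

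Let us show that they form an invariant family. Let $\rho\in\mathcal F$ and $A=A_1\otimes\cdots\otimes A_N$. We may assume that the $A_i$ are contractions and that $p=\tr(A\rho A^*)>0$. On each of $n$ copies of $\rho$, party $i$ performs the measurement with Kraus operators $A_i$ and $(Id-A_i^*A_i)^{1/2}$, and announces the outcome. The parties keep the first copy on which they all obtained the first outcome. If there is no such copy, they prepare a fixed product state $\tau$. This LOCC channel sends $\rho^{\otimes n}$ to
$$\big(1-(1-p)^n\big)\,p^{-1}A\rho A^*+(1-p)^n\tau.$$
Letting $n\to\infty$, we get $p^{-1}A\rho A^*\in\mathcal F$. So the family of cones is invariant. By corollary \ref{invariant}, it is preserved by PPT maps.

Let $\mathcal S$ be the set of cuts $S$ such that $\rho^{t_S}\ge0$ for all $\rho\in\mathcal F$. Then $\mathcal F\subset\PPT(\mathcal S)$. For each cut $T\notin\mathcal S$, choose a member of $\mathcal F$ whose partial transpose on $T$ has a negative eigenvalue. Let $\rho\in\mathcal F$ be the tensor product of these members, or any member if there is no such $T$. Every partial transpose of a state has a positive eigenvalue, so $\rho$ satisfies the hypothesis of lemma \ref{activation}. All powers $\rho^{\otimes n}$ lie in $\mathcal F$. Hence $\PPT(\mathcal S)\subset\mathcal F$.

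For uniqueness, we use the states of D\"ur and Cirac (\cite{dur}). For $S\subset\{1,\ldots,N\}$, let $e_S\in(\C^2)^{\otimes N}$ be the basis vector with $e_2$ in the positions of $S$ and $e_1$ elsewhere. For a cut $S$, the matrix
$$Id+e_\emptyset e_{\emptyset^c}^t+e_{\emptyset^c}e_\emptyset^t-e_Se_S^t-e_{S^c}e_{S^c}^t$$
is positive semidefinite, and $S$ is the only cut on which its partial transpose is not. So different sets of cuts give different families.

Finally, $\PPT(\mathcal S)$ is a closed spectrahedral shadow in each dimension, and it is preserved by tensor products. An LOCC channel sends a state to a sum of its local images, and local images preserve the positivity of each partial transpose.
\end{proof}

\begin{example}\label{sharp}
Let $N=2$. None of the three main hypotheses of theorem \ref{classification} can be dropped.
\begin{enumerate}
\item The separable states satisfy all hypotheses except representability.
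\item The states with a symmetric extension to two copies of the second party form spectrahedral shadows. They are preserved by tensor products, and by LOCC channels in which only the first party sends messages. So communication in both directions is needed.
\item The states $\rho$ such that $\sigma\le\rho\le2\sigma$ for some PPT matrix $\sigma$ form spectrahedral shadows preserved by LOCC channels $($compare \cite{regula}$)$. They include states that are not PPT, but no entangled pure state. So tensor products are needed.
\end{enumerate}
\end{example}

In the next corollary, the condition on the zero sets holds whenever $\mathcal E$, or a strictly increasing function of it such as $2^{\mathcal E}$, has a closed representable epigraph in each dimension.

\begin{corollary}\label{monotones}
Let $\mathcal E$ be a function on the bipartite states of all dimensions, with values in $[0,\infty]$. Assume that $\mathcal E$ vanishes on some state, but not on all states, and that its zero set in each dimension is closed and representable.
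\begin{itemize}
\item[a)] If $\mathcal E$ does not increase under LOCC channels and $\mathcal E(\rho\otimes\sigma)\le\mathcal E(\rho)+\mathcal E(\sigma)$, then $\mathcal E(\rho)=0$ if and only if $\rho$ is PPT.
\item[b)] If $\mathcal E$ does not increase on average under local measurements, then $\mathcal E$ vanishes on every PPT state.
\end{itemize}
In neither case is $\mathcal E$ an upper bound for the distillable key.
\end{corollary}
\begin{proof}
In $a)$, the zero sets satisfy the hypotheses of theorem \ref{classification}. In $b)$, every nonzero local image of $\rho$ is proportional to an outcome of a local measurement that occurs with positive probability. So the cones over the zero sets form an invariant family, and corollary \ref{invariant} applies. The last assertion follows because there are PPT states with positive distillable key (\cite{hhho}).
\end{proof}

Item $a)$ also limits what such monotones can prove about distillation. They are positive on every state that is not PPT, including the undistillable ones announced in \cite{faisal}.

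Our last application shows that the PPT mixtures of \cite{jmg} are optimal for detecting genuine multipartite entanglement. A PPT mixture is a convex combination of states each of which has a positive partial transpose on some cut.

\begin{corollary}\label{mixtures}
If an invariant family of closed representable cones contains every state that is a product across some cut, then it contains every PPT mixture.
\end{corollary}
\begin{proof}
Fix a cut $S$. Let $\rho$ be the product of a GHZ state of the parties in $S$ and a GHZ state of the other parties. Its powers are products across $S$, so they belong to the family. Every other cut divides one of the two GHZ states. By lemma \ref{activation} and corollary \ref{invariant}, the family contains $\PPT(\{S\})$. Now use convexity.
\end{proof}

\section{A Gap for the Schmidt Number}

In this section $N=2$, and we consider one cone in one dimension, with no invariance assumption.

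Identify $\C^k\otimes\C^m$ with the $k\times m$ matrices, and let $\hat X$ be the vector corresponding to the matrix $X$. The Schmidt number of a state is the least $r$ such that the state is a sum of matrices $\hat X\hat X^*$ with $\text{rank}(X)\le r$ (\cite{terhal}). For each $r$, these sums form a closed convex cone. Local images do not increase the Schmidt number.

\begin{theorem}\label{schmidt1}
Let $k\ge3$. Every representable cone in $H_{(k,k)}$ that contains the separable states contains a state of Schmidt number at least $k-1-\lfloor\sqrt{2k-3}\rfloor$.
\end{theorem}
\begin{proof}
Johnston and Lovitz proved that, for $n\ge2$, there is a PPT state of $M_n\otimes M_n$ of Schmidt number at least $n-\lfloor\sqrt{2n-1}\rfloor$ (\cite{johnston}). Take $n=k-1$ and mix this state with a small multiple of $Id$. The result is strictly PPT, and it satisfies the same bound by closedness. By corollary \ref{relaxation}, it is a local image of a state in the cone.
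\end{proof}

If the cone also contains the states of Schmidt number two, then nothing is lost. To prove it, let $3\le k\le m$ and divide the $k\times m$ matrices into blocks, with a $2\times2$ block in the upper left corner. For $W\in H_{(k,m)}$, write $W[X]=\hat X^*W\hat X$.

\begin{lemma}\label{rank2}
Assume that $f(Z,U)=W\left[\begin{smallmatrix}Id&U\\Z&ZU\end{smallmatrix}\right]$ is a sum of squares of real polynomials. Then there is a real linear functional $\ell$ such that, for all $Z$, $U$ and $Y$,
\begin{equation}\label{twoineq}
W\begin{bmatrix}Id&U\\Z&Y\end{bmatrix}+\ell(Y-ZU)\ge0\qquad\text{and}\qquad W\begin{bmatrix}0&U\\Z&Y\end{bmatrix}\ge|\ell(ZU)|.
\end{equation}
\end{lemma}
\begin{proof}
Let $f=\sum_jq_j^2$. Since $f$ has degree at most $2$ in $Z$ and at most $2$ in $U$, each $q_j$ has degree at most $1$ in $Z$ and at most $1$ in $U$. Let $\beta_j(Z,U)$ be its real bilinear part. Comparing terms of bidegree $(2,2)$, we see that $\beta_j$ vanishes whenever $ZU=0$.

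Restrict $\beta_j$ to the case in which $Z$ has a single nonzero row $z^t$ and $U$ has a single nonzero column $u$, in fixed positions. It takes the form $\text{Re}(z^tBu)+\text{Re}(z^tB'\bar u)$, with $B,B'\in M_2$. Multiplying $z$ and $u$ by phases, we find that $z^tBu=z^tB'\bar u=0$ whenever $z^tu=0$. Take $z=(1,s)^t$ and $u=(-s,1)^t$, with $s\in\C$. The first equation shows that $B$ is a multiple of $Id$. The second shows that $B'=0$, because the functions $1,s,\bar s,|s|^2$ are linearly independent. By bilinearity, $\beta_j$ is a real linear function of $ZU$.

Thus $f(Z,U)=Q(Z,U,ZU)$, where $Q(Z,U,Y)$ is a sum of squares of real affine functions. The difference
$$\Delta(Z,U,Y)=Q(Z,U,Y)-W\begin{bmatrix}Id&U\\Z&Y\end{bmatrix}$$
has degree at most $2$ and vanishes for $Y=ZU$. Give $Z$, $U$ and $Y$ the bidegrees $(1,0)$, $(0,1)$ and $(1,1)$. Each bihomogeneous part of $\Delta$ vanishes for $Y=ZU$. We examine these parts.

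The parts of bidegrees $(a,0)$ and $(0,a)$ do not involve $Y$, so they are zero. The part of bidegree $(2,2)$ is a quadratic form in $Y$ that vanishes on the matrices of rank at most $2$. It is zero, by polarization on matrices of rank one.

The part of bidegree $(2,1)$ is a bilinear form $b(Z,Y)$. If $z_1,z_2$ are the columns of $Z$, then $b((z_1,z_2),z_1y^t)=0$ for all $y$. Subtracting the case $z_2=0$, we get $b((0,z_2),z_1y^t)=0$ for all $z_1,z_2,y$. The same holds with the columns exchanged, so $b=0$. The part of bidegree $(1,2)$ is zero in the same way.

Only the part of bidegree $(1,1)$ remains. It is a linear functional $\ell(Y)$ plus a bilinear form in $(Z,U)$, so $\Delta=\ell(Y-ZU)$. Now the first inequality of $(\ref{twoineq})$ is $Q\ge0$. The quadratic part of $Q$ is also nonnegative, that is, $W\left[\begin{smallmatrix}0&U\\Z&Y\end{smallmatrix}\right]\ge\ell(ZU)$. Replacing $(Z,U,Y)$ by $(iZ,iU,iY)$ changes the sign of the right side and not the left side. This gives the second inequality.
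\end{proof}

\begin{theorem}\label{schmidt2}
Let $3\le k\le m$. Every representable cone in $H_{(k,m)}$ that contains the states of Schmidt number at most $2$ contains a state of Schmidt number $k$.
\end{theorem}
\begin{proof}
We may assume that the cone $C$ consists of positive semidefinite matrices. Suppose that all its states have Schmidt number less than $k$.

The matrix $X(Z,U)=\left(\begin{smallmatrix}Id&U\\Z&ZU\end{smallmatrix}\right)$ has rank $2$, so $P=\hat X\hat X^*$ is a polynomial map into $C$. Let $(Z^0,U^0)$ and $D\ge4$ be given by theorem \ref{main}. Notice that
$$X(Z^0+tZ,U^0+tU)=\begin{pmatrix}Id&0\\Z^0&t\,Id\end{pmatrix}X(Z,U)\begin{pmatrix}Id&U^0\\0&t\,Id\end{pmatrix},$$
and the two outer factors are invertible. Hence $L(P)$ is a local image of an element of $C$ for every $D$-positive $L$.

Let $W$ satisfy $W[X]\ge0$ for all $X$ of rank less than $k$. Then $\tr(WL(P))\ge0$ for every $D$-positive $L$. By lemma \ref{extension}, the polynomial $W[X(Z,U)]$ is a sum of squares. So every such $W$ satisfies $(\ref{twoineq})$ for some $\ell$. We will use the fact that a state on which all these $W$ are nonnegative has Schmidt number less than $k$, by separation.

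Assume first that $m\ge4$. There is a $k\times m$ matrix $X'$ of rank $k$ whose upper left $2\times2$ block is zero: put ones in the positions $(1,3)$ and $(2,4)$, and match the other $k-2$ rows with distinct columns among the other $m-2$. By $(\ref{twoineq})$, $W[X']\ge0$ for every such $W$. So the pure state defined by $X'$ has Schmidt number less than $k$, which is false.

Now assume that $k=m=3$, and let
$$X_1=Id,\qquad X_2=\begin{pmatrix}0&0&1\\0&0&0\\1&0&2i\end{pmatrix}.$$
By $(\ref{twoineq})$, we have $W[X_1]\ge-\ell(1)$ and $W[X_2]\ge|\ell(1)|$. Thus $W[X_1]+W[X_2]\ge0$ for every such $W$. Therefore
$$\hat X_1\hat X_1^*+\hat X_2\hat X_2^*=\sum_j\hat Y_j\hat Y_j^*$$
for some singular matrices $Y_j$. Each $\hat Y_j$ lies in the range of the left side, so $Y_j=a_jX_1+b_jX_2$. Comparing coefficients, we get $\sum_j|a_j|^2=1$ and $\sum_jb_j\bar a_j=0$.

However, $\det(aX_1+bX_2)=a(a+ib)^2$. So for each $j$, either $a_j=0$ or $b_j=ia_j$. In both cases $b_j\bar a_j=i|a_j|^2$. Hence $\sum_jb_j\bar a_j=i$, which is a contradiction.
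\end{proof}

\begin{corollary}\label{kpositive}
Let $2\le r<\min(k,m)$. The states of $M_k\otimes M_m$ of Schmidt number at most $r$ do not form a representable set. The cone of $r$-positive maps from $M_k$ to $M_m$ is not a spectrahedral shadow.
\end{corollary}
\begin{proof}
The first assertion follows from theorem \ref{schmidt2} and remark \ref{closure}. The cone generated by these states is dual to the cone of Choi matrices of $r$-positive maps (\cite{terhal}). The dual of a spectrahedral shadow is a spectrahedral shadow (\cite{gn}).
\end{proof}

\section{Relative Entropy Programs}

Here we show that definition \ref{defrep} covers the usual extensions of semidefinite programming.

Let $\phi(\lambda)=\log\lambda$, or $\phi(\lambda)=\lambda^\alpha$ with $0<\alpha<1$. For positive definite $X,Y\in M_s$, the perspective
$$G_\phi(X,Y)=X^{1/2}\phi(X^{-1/2}YX^{-1/2})X^{1/2}$$
is jointly concave (\cite{effros}). So the closure $K_\phi^s$ of
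$$\{(X,Y,T):\ X,Y>0,\ T\le G_\phi(X,Y)\}$$
is a convex cone. For $s=1$, these are the exponential cone and the power cones. In general, they are the operator relative entropy cone of \cite{fsp} and the cones of weighted matrix geometric means.

\begin{lemma}\label{perspective}
The cone $K_\phi^s$ is the set of finite sums of triples $(a\,vv^*,b\,vv^*,\tau\,vv^*)$, with $(a,b,\tau)\in K_\phi^1$ and $v\in\C^s$. It is representable.
\end{lemma}
\begin{proof}
Let $K'$ be the set of these sums. If $a,b>0$ and $\tau\le a\phi(b/a)$, then $(aX,bX,\tau X)\in K_\phi^s$ for every $X>0$. Taking limits and sums, we get $K'\subset K_\phi^s$.

Conversely, let $X,Y>0$ and $T\le G_\phi(X,Y)$. Write $X^{-1/2}YX^{-1/2}=\sum_i\lambda_iu_iu_i^*$ with orthonormal $u_i$, and put $v_i=X^{1/2}u_i$. Then
$$(X,Y,G_\phi(X,Y))=\sum_i(v_iv_i^*,\ \lambda_iv_iv_i^*,\ \phi(\lambda_i)v_iv_i^*).$$
Since $(0,0,-1)\in K_\phi^1$, it follows that $(X,Y,T)\in K'$. The closed cone $K_\phi^1$ contains no line, so it has a compact base. Hence $K'$ is generated by a compact subset of an affine hyperplane that misses the origin, and $K'$ is closed. Thus $K'=K_\phi^s$.

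Finally, $K_\phi^1$ is generated by the analytic curve $(1,\lambda,\phi(\lambda))$, $\lambda>0$, together with $(0,0,-1)$, $(0,1,0)$ and, for the powers, $(1,0,0)$. Moreover, $vv^*$ is a linear function of $ww^t$, where $w=(\text{Re}\,v,\text{Im}\,v)$. So $K'$ is a sum of at most four cones of the form $K(\Pi)$.
\end{proof}

For $\rho,\sigma\ge0$ in $M_k$, let $\mathrm D(\rho\|\sigma)=\tr(\rho\log\rho-\rho\log\sigma)$ if the range of $\rho$ is contained in the range of $\sigma$, and let $\mathrm D(\rho\|\sigma)=\infty$ otherwise. This function is lower semicontinuous. For positive definite arguments, the next theorem follows from the formula of \cite{fsp}. We add a variable $R$ in order to include singular arguments.

\begin{theorem}\label{entropy}
The cone $\{(\rho,\sigma,\tau):\ \rho,\sigma\ge0,\ \mathrm D(\rho\|\sigma)\le\tau\}$ is representable.
\end{theorem}
\begin{proof}
Let $u=\sum_ie_i\otimes e_i$ and $K=K_{\log}^{k^2}$. By lemma \ref{perspective}, it suffices to show that, for $\rho,\sigma\ge0$, we have $\mathrm D(\rho\|\sigma)\le\tau$ if and only if there are Hermitian matrices $R$ and $T$ with
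\begin{equation}\label{program}
R\ge0,\qquad Ru=0,\qquad(\rho\otimes Id-R,\ Id\otimes\sigma^t,\ T)\in K,\qquad-u^*Tu\le\tau.
\end{equation}

Suppose that $\mathrm D(\rho\|\sigma)\le\tau$. Take spectral decompositions $\rho=\sum_ip_ix_ix_i^*$ and $\sigma=\sum_jq_jy_jy_j^*$. Put $v_{ij}=x_i\otimes\bar y_j$, so that $|u^*v_{ij}|=|y_j^*x_i|$. Define
$$R=\sum_{i,j:\ q_j=0}p_i\,v_{ij}v_{ij}^*,\qquad T=\sum_{i,j:\ p_i,q_j>0}p_i\log(q_j/p_i)\,v_{ij}v_{ij}^*.$$
The condition on the ranges gives $Ru=0$. The triple in $(\ref{program})$ lies in $K$ by lemma \ref{perspective}, and $-u^*Tu=\mathrm D(\rho\|\sigma)$. So $(\ref{program})$ holds. Notice that if $\rho,\sigma>0$, then this $T$ equals $G_{\log}(\rho\otimes Id,Id\otimes\sigma^t)$.

Conversely, suppose that $(\ref{program})$ holds, and let $R\le c\,Id$. For $\epsilon>0$, add to the triple in $(\ref{program})$ the following elements of $K$:
$$(R,\ \epsilon R,\ (\log\epsilon)R),\qquad(0,\ \epsilon(c\,Id-R),\ 0),\qquad(\epsilon Id,\ \epsilon Id,\ 0).$$
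With $\rho_\epsilon=\rho+\epsilon Id$ and $\sigma_\epsilon=\sigma+(c+1)\epsilon Id$, we obtain
$$(\rho_\epsilon\otimes Id,\ Id\otimes\sigma_\epsilon^t,\ T+(\log\epsilon)R)\in K.$$
The first two entries are positive definite, so $T+(\log\epsilon)R\le G_{\log}(\rho_\epsilon\otimes Id,Id\otimes\sigma_\epsilon^t)$. Evaluating at $u$, we get $\mathrm D(\rho_\epsilon\|\sigma_\epsilon)\le-u^*Tu\le\tau$. Now let $\epsilon\to0$.
\end{proof}

Thus all results of Sections 2 and 3 about representable sets apply to programs with finitely many relative entropy constraints. This includes lower bounds on von Neumann entropies and on conditional entropies. In particular, for local dimensions at least $4$, Fawzi's theorem extends to these programs.

\begin{corollary}\label{faithful}
Let $k,m\ge4$. The set of separable states of $M_k\otimes M_m$ is not representable. Hence no nonnegative function that vanishes exactly on the separable states has a representable epigraph.
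\end{corollary}
\begin{proof}
There is an entangled PPT state of $M_{k-1}\otimes M_{m-1}$ (\cite{pawel}). Mixing it with a small multiple of $Id$, we get an entangled strictly PPT state. It is not a local image of a separable state. Now apply corollary \ref{relaxation} and remark \ref{closure}.
\end{proof}

\end{document}
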